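\documentclass[10pt]{amsart}
\usepackage[a4paper,marginratio=1:1]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddb}{i\partial\overline{\partial}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\title{Einstein fillings of contact three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C25; Secondary 32Q20, 32T15, 32V05, 57K33.}
\keywords{Asymptotically complex hyperbolic Einstein metrics; Cheng--Yau metrics;
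self-dual metrics; overtwisted contact structures}

\begin{document}

\begin{abstract}
We show that every closed contact three-manifold is the boundary at infinity of an
asymptotically complex hyperbolic Einstein four-manifold. If the contact structure is
overtwisted, the filling can be any oriented handlebody with the given boundary and with
handles of index at most two. The metrics are obtained by joining Cheng--Yau metrics along
transverse knots through two necks, one self-dual and one K\"ahler, whose twists cancel.
\end{abstract}

\maketitle

\section*{Introduction}

The K\"ahler-Einstein metrics of Cheng and Yau \cite{CY} on strictly pseudoconvex domains are
the basic examples of asymptotically complex hyperbolic (ACH) Einstein metrics. An ACH metric
induces on the boundary a contact structure $\xi$ and a CR structure $J$ on $\xi$, its
\emph{conformal infinity}. The existence problem of the subject is to decide which boundaries
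occur for Einstein metrics. Biquard and Rollin \cite[Section 1.2]{BR} ask which manifolds carry
such a conformal infinity, and Matsumoto \cite[Section 4]{M2} asks for constructions that reach
CR structures far from those known to be fillable.

Roth \cite{Ro} and Biquard \cite{Bi} filled the CR structures close to the standard sphere.
Matsumoto \cite{M1} did the same near the boundary of any strictly pseudoconvex domain in a
Stein manifold of dimension at least three. Such deformations do not change the contact structure.
Other boundaries were found by Calderbank and Singer \cite{CS}, whose self-dual metrics fill
lens spaces, and by Biquard and Rollin \cite{BR}, who obtained connected sums by adapting the
1-handle gluing of Mazzeo and Pacard \cite{MP}. To our knowledge, all contact
three-manifolds filled so far are tight.

In this paper we prove that, in real dimension four, the Einstein equation puts no restriction
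at all on the contact boundary. Contact structures are cooriented throughout, and they induce the
boundary orientation. We call a metric $g$ \emph{strictly stable} if the operator
$L_g=\nabla^*\nabla-2\mathring{R}$ satisfies
\begin{equation}\label{eq:stable}
 (L_gh,h)\ge c\norm{h}^2
\end{equation}
for some $c>0$ and all compactly supported symmetric 2-tensors $h$.

\begin{thm}\label{thm:main}
Let $(M,\xi)$ be a closed connected contact three-manifold. Then there is a compact oriented
four-manifold $\overline{X}$ with boundary $M$ whose interior carries a strictly stable Einstein
ACH metric with conformal infinity $(\xi,J)$, for some CR structure $J$.
\end{thm}

Strict stability implies that all CR structures near $J$ are conformal infinities of Einstein
metrics as well \cite[Th\'eor\`eme I.4.8]{Bi}. Every closed oriented three-manifold has a contact
structure, so the answer to the question of Biquard and Rollin in dimension three is
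that all of them occur. This includes manifolds with no tight contact structure, such as the
Poincar\'e sphere with reversed orientation \cite{EH}.

An overtwisted contact manifold does not bound any strictly pseudoconvex complex surface.
For Einstein metrics the situation is the opposite: one can even prescribe the filling.

\begin{thm}\label{thm:ot}
Let $\overline{X}$ be a compact connected oriented four-manifold built from handles of index at
most two, and let $\xi$ be any overtwisted contact structure on its boundary. Then the interior of
$\overline{X}$ carries a strictly stable Einstein ACH metric with conformal infinity $(\xi,J)$,
for some $J$.
\end{thm}

For instance, each of the infinitely many contact structures on $S^3$ is induced by an Einstein
metric on the ball, the tight one by the complex hyperbolic metric.
Note that neither theorem prescribes $J$. The Dirichlet problem for a given CR structure, and the
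analogues of our results in higher dimensions, are not settled here.

Both theorems come from one gluing construction. A framed transverse knot $K$, oriented
positively, has a neighborhood with coordinates $(u,re^{i\vartheta})\in\R/\Z\times\C$ in which
$\xi=\ker(du+2r^2d\vartheta)$ and the framing is $\vartheta=0$. Let $K'$ be a second such knot,
with primed coordinates. Put $y=2r^2$ near $K$, and $(u,\vartheta,y)=(u',-\vartheta',-2r'^2)$
near $K'$. If we replace $K\cup K'$ with the torus $\{y=0\}$, the contact structure extends as
\begin{equation}\label{eq:sum}
 \ker(du+y\,d\vartheta).
\end{equation}
This is the \emph{contact fiber sum} \cite[Section 7.4]{Ge}. It is the effect on the boundary of
attaching a \emph{round handle} $S^1\times D^2\times[0,1]$ to a four-manifold along the framed
neighborhoods of $K$ and $K'$. By a \emph{Stein domain} we mean a finite disjoint union of smoothly
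bounded strictly pseudoconvex domains in Stein surfaces.

\begin{thm}\label{thm:glue}
Let $\overline{X}$ be obtained from a Stein domain $\overline{\Omega}$ by attaching round handles
along finitely many pairs of mutually disjoint transverse knots in $\partial\Omega$, with arbitrary
framings. Then the interior of $\overline{X}$ carries a strictly stable Einstein ACH metric whose
contact structure at infinity is the fiber sum of $\partial\Omega$ along these pairs.
\end{thm}

Let us describe the proof. We want to continue the Cheng--Yau metric over the handle by an
Einstein metric with torus symmetry. The rotation $\partial_\vartheta$ of the disk becomes tangent
to the contact planes at $y=0$, which never happens on the boundary of a holomorphic disk bundle.
So we leave K\"ahler geometry and use an explicit self-dual neck, given by the ansatz of
Calderbank and Pedersen \cite{CP}. This creates a second difficulty. The neck is twisted: when its
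circle factor has period $2\pi m$, it shifts the framing by $2m$, and gluing is possible only as
$m\to\infty$. Thus it cannot by itself produce a handle with a prescribed framing.
We therefore construct another neck, which is K\"ahler and has exactly the opposite twist.
When the two are used in series, the topology is independent of $m$.

For the linear analysis we show that every piece is strictly stable. On the K\"ahler pieces we
follow the idea of \cite{M1}, which is to convert the problem into one about $\dbar$ with weights.
The K\"ahler neck contains an entire complex line, and we use a weight that is singular along it.
The gluing errors can be made small in $L^2$, so no further linear theory is needed.

The paper is organized as follows. Section 1 collects facts on ACH metrics and puts the
Cheng--Yau metric into a normal form near a transverse knot. The two necks are constructed in
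Section 2. In Section 3 we prove Theorem \ref{thm:glue} and deduce the other two theorems.
The appendix gives a short proof of the strict stability of the Cheng--Yau metric on a Stein
domain. This two-dimensional case is not covered by \cite{M1}; it also follows from
\cite[Proposition B]{BR}.

\section{ACH metrics and the Cheng--Yau metric near a transverse knot}

Einstein metrics are normalized by $\Ric(g)=-3g$. For a tensor $T$ and a positive function $W$,
we write $T=\OO(W)$ if $\abs{\nabla^jT}\le C_jW$ for all $j\ge0$. \emph{Bounded geometry} means
that the injectivity radius is positive and the curvature is $\OO(1)$. We fix $\alpha\in(0,1)$.

\subsection{ACH metrics}\label{subsec:ACH}

We use the definition of \cite[Section 2]{M2}, which is that of \cite{M1} with $\varphi=x^2$.

\begin{dfn}
Let $\overline{X}$ be a compact four-manifold with interior $X$ and boundary $M$. Let
$\xi=\ker\theta$ be a contact structure on $M$, and $J$ a complex structure on $\xi$ whose Levi
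form $\gamma=d\theta(\cdot,J\cdot)$ is positive. A metric $g$ on $X$ is \emph{ACH with conformal
infinity $(\xi,J)$} if, in some collar $M\times[0,\varepsilon)$ with second coordinate $\varphi$
and for some $\delta>0$,
\begin{equation}\label{eq:ACH}
 g-g_\theta\in\varphi^\delta C^{2,\alpha},\qquad
 g_\theta=\frac{d\varphi^2+\theta^2}{2\varphi^2}+\frac{\gamma}{2\varphi}.
\end{equation}
The H\"older norm is taken with respect to $g_\theta$.
\end{dfn}

This condition can be checked locally. Call $g$ \emph{locally ACH} if \eqref{eq:ACH} holds near
each boundary point, for some defining function $\varphi$ and some smooth tensors $\theta$,
$\gamma$ on $\overline{X}$ that restrict to a contact form and a Levi form for it.
The metric $g_\theta$ changes only by $\OO(\varphi^{1/2})$ if we multiply $\varphi$, $\theta$,
$\gamma$ by the same positive function, add to $\theta$ a form divisible by $\varphi$, or alter
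$\gamma$ without changing $\gamma|_\xi$. Moreover, once $\varphi$ is fixed, $g$ determines the
covector $\pm\theta$ and the form $\gamma|_\xi$ at each point of $M$. Hence, if $\xi$ is
coorientable, the local data can be patched by a partition of unity. Any collar whose fibers are
tangent to $\ker\theta$ along $M$ then shows that $g$ is ACH.

\subsection{The Siegel domain}

Write $z=re^{i\vartheta}$ and $w=u+iv$. On $\HH=\{\varphi>0\}\subset\C^2$, where
$\varphi=v-\abs{z}^2$, the form $\omega_0=\ddb(-\log\varphi)$ defines the complex hyperbolic metric
\begin{equation}\label{eq:g0}
 g_0=\frac{d\varphi^2+(du+2r^2d\vartheta)^2}{2\varphi^2}+\frac{2\abs{dz}^2}{\varphi}.
\end{equation}
It is invariant under translations in $u$, rotations in $\vartheta$, and the dilations
$(z,w)\mapsto(R^{1/2}z,Rw)$. By this invariance, $d\log\varphi$, $d\log v$ and $v^{-1}du$ are
$\OO(1)$. The volume form is a constant times $\varphi^{-3}d\varphi\,dv\,du\,d\vartheta$, so
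\begin{equation}\label{eq:volume}
 \int_{\{R\le v\le 2R,\ 0\le u\le\ell\}}(\varphi/v)^4\,dV=C\ell/R.
\end{equation}

\begin{lem}\label{lem:decay}
Let $V'\Subset V\Subset\C^2$ be open, $0<\delta\le2$ and $0<\varepsilon\le1$. Suppose that
$(\omega_0+\ddb U)^2=e^{3U}\omega_0^2$ and $U=\OO(\varepsilon\varphi^\delta)$ on $V\cap\HH$.
Then $U=\OO(\varepsilon\varphi^2)$ on $V'\cap\HH$. The constants depend only on $V$, $V'$,
$\delta$ and the constants in the hypothesis.
\end{lem}

\begin{proof}
Let $\Delta=g_0^{i\bar{j}}\partial_i\partial_{\bar{j}}$. Expanding the equation gives
$(\Delta-3)U=\OO(\varepsilon\varphi^{2\delta})$. Take $\chi\in C_c^\infty(V)$ equal to $1$ near
$\overline{V'}$. Since $d\chi=\OO(\varphi^{1/2})$,
\[
 (\Delta-3)(\chi U)=\OO(\varepsilon\varphi^{\delta'}),\qquad
 \delta'=\min\{2\delta,\delta+\tfrac12,2\}.
\]
We have $\Delta\varphi^{\delta'}=\delta'(\delta'-2)\varphi^{\delta'}\le0$, and $\chi U$ tends to
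zero at the boundary of $V\cap\HH$. The maximum principle gives
$\abs{\chi U}\le C\varepsilon\varphi^{\delta'}$, and Schauder estimates on unit balls give
$\chi U=\OO(\varepsilon\varphi^{\delta'})$. Finitely many repetitions lead to the exponent $2$.
\end{proof}

\subsection{Strict stability}\label{subsec:stability}

If the curvature is bounded, \eqref{eq:stable} implies $(L_gh,h)\ge c'\norm{h}_{H^1}^2$.
Therefore, if $g'$ is sufficiently $C^2$-close to $g$ on an open set, then \eqref{eq:stable} holds
for $g'$, with constant $c/2$, for all $h$ supported in that set.

For a K\"ahler-Einstein surface, $L_g$ preserves Hermitian and anti-Hermitian tensors.
By Koiso \cite[Section 7]{Ko} (see also \cite[Section 2.1]{M1}), it acts on the former as
$\Delta_d+6$ acts on $(1,1)$-forms. On the latter it is, up to a positive constant, a restriction
of the Dolbeault Laplacian on $T^{1,0}$-valued $(0,1)$-forms. The conjugate Hodge star
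intertwines this with the Dolbeault Laplacian $\Box$ on $(2,1)$-forms with values in the
holomorphic cotangent bundle $T^*$. We study $\Box$ by means of H\"ormander's estimate in the
following form.

\begin{thm}[Demailly {\cite[Sections 4 and 5]{De}}]\label{thm:dbar}
Let $\omega$ be a K\"ahler form on a Stein surface and $c>0$. Let $E$ be either a Hermitian
holomorphic vector bundle with curvature at least $c\,\omega\otimes\mathrm{id}$ in the sense of
Nakano, or the trivial line bundle with a possibly singular metric $e^{-\Psi}$ such that
$\ddb\Psi\ge c\,\omega$. Then every $\dbar$-closed $E$-valued $L^2$ form $\beta$ of type $(2,q)$,
$q\ge1$, can be written as $\dbar\nu$ with $\norm{\nu}^2\le c^{-1}\norm{\beta}^2$.
\end{thm}

\subsection{The Cheng--Yau metric}

Let $\Omega$ be a Stein domain. Its Cheng--Yau metric $g_\Omega$ is ACH and has bounded geometry.
The K\"ahler form is $\omega=\ddb(-\log\varphi_\Omega)+\omega'$, where
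$\varphi_\Omega\in C^{3,\alpha}(\overline{\Omega})$ is a defining function and $\omega'$ is smooth
on $\overline{\Omega}$. Furthermore, near the boundary, $\omega=\OO(1)$ with respect to
$\ddb(-\log\varphi)$ for any smooth defining function $\varphi$.
See \cite{CY}, \cite{LM} and \cite[Section 1.1]{M1}.
By Proposition \ref{prop:CY}, $g_\Omega$ is strictly stable.

Let $\Z$ act on $\C^2$ by $w\mapsto w+1$. An \emph{adapted chart} at a framed transverse knot
$K\subset\partial\Omega$ is a biholomorphism from a neighborhood of $K$ onto a neighborhood of the
circle $\{z=0,\,v=0\}\subset\C^2/\Z$ that takes $K$ to this circle, $\Omega$ to $\HH/\Z$, and the
framing to $\vartheta=0$.

\begin{lem}\label{lem:chart}
Given a framed transverse link in $\partial\Omega$, we can deform $\Omega$ through Stein domains,
and the link through transverse links, so that every component has an adapted chart.
In an adapted chart,
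\begin{equation}\label{eq:seed}
 g_\Omega-g_0=\OO(\varphi^2)\qquad\text{for small $v$}.
\end{equation}
\end{lem}

\begin{proof}
We use the first steps of the Chern--Moser normalization \cite{CM}. By approximation, assume that
$\partial\Omega$ and the link are real analytic. For each component $K$, choose a positive real
analytic parametrization $c\colon\R/\Z\to K$ and a real analytic section $Z$ of
$T^{1,0}\partial\Omega$ along $c$ that gives the framing. Extend both holomorphically in the
parameter. Embed the ambient surface in some $\C^N$, and compose $(z,w)\mapsto c(w)+zZ(w)$ with a
holomorphic retraction onto it. This gives coordinates near $K$ in which
\[
 \Omega=\{v>a(u)\abs{z}^2+\im(b(u)z^2)+O(\abs{z}^3)\},\qquad a>0.
\]
In the coordinates $(a(w)^{1/2}z,\,w-b(w)z^2)$ this becomes $v>\abs{z}^2+E(z,u)$ with
$E=O(\abs{z}^3)$. Cut off $E$ so that it vanishes for $\abs{z}\le\varepsilon$ and is unchanged for
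$\abs{z}\ge2\varepsilon$. The change is $O(\varepsilon)$ in $C^2$, so it preserves strict
pseudoconvexity, and it yields an adapted chart.

In an adapted chart $\log(\varphi_\Omega/\varphi)$ is $C^2$ up to the boundary. Hence
$\omega-\omega_0$ has bounded Euclidean coefficients, and $\abs{\omega-\omega_0}\le C\varphi$.
By interpolation, $\omega-\omega_0=\OO(\varphi^{1/2})$. Put $U=\frac13\log(\omega^2/\omega_0^2)$.
Both metrics are Einstein, so $\omega=\omega_0+\ddb U$, and Lemma \ref{lem:decay} gives
\eqref{eq:seed}.
\end{proof}

By Gray's stability theorem and isotopy extension, this deformation does not change the contact
manifold with its framed link.

We will need one particular Stein domain. Let $\varkappa$ be a smooth concave function on $[0,1]$
that equals $v$ near $0$ and $1-v$ near $1$, and has a nondegenerate maximum. Then
$(\log\varkappa)''<0$, so
\begin{equation}\label{eq:aux}
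 \Omega_0=\{0<v<1,\ \abs{z}^2<\varkappa(v)\}\subset\C^2/\Z
\end{equation}
is a Stein domain, diffeomorphic to $S^1\times B^3$. The knots $K_0=\{z=0,\,v=0\}$ and
$K_1=\{z=0,\,v=1\}$ have the adapted charts $(z,w)$ and $(z,i-w)$.

\section{Two Einstein necks}

Let $\overline{N}$ be a four-manifold with boundary, with interior $N$. Suppose it carries an
$\R$-action, called translation, and a smooth function $u$ that increases by $s$ under
translation by $s$. Suppose also that $\overline{N}$ has two disjoint invariant open subsets, the
\emph{ends}, whose complement is compact modulo translations. Each end is to be identified with a
set $\{v>v_0\}\subset\overline{\HH}$ in such a way that $\re w=\pm u$ and the translation by $2\pi$
becomes $(z,w)\mapsto(z,w\pm2\pi)$.

\begin{dfn}
A translation invariant Einstein metric $g_N$ makes $N$ a \emph{neck} if the following hold.
\begin{itemize}
\item[(N1)] $g_N$ is complete, has bounded geometry, and is locally ACH.
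\item[(N2)] $g_N$ is strictly stable.
\item[(N3)] For some $\delta>0$, $g_N-g_0=\OO(v^{-\delta})$ on each end. For large $R$, the end
carries a translation invariant, locally ACH metric $g_R$ that induces the standard contact
structure, equals $g_N$ for $v\le R$ and $g_0$ for $v\ge2R$, and satisfies, uniformly in $R$,
\[
 g_R-g_0=\OO(R^{-\delta}),\qquad \Ric(g_R)+3g_R=\OO\bigl(R^{-\delta}(\varphi/v)^2\bigr)
 \qquad\text{on $\{R\le v\le2R\}$}.
\]
\end{itemize}
\end{dfn}

\subsection{The self-dual neck}

Let $f$ be a positive function of $\tau=\eta+i\rho$, $\rho>0$. With two further variables
$u\in\R$ and $\psi\in\R/2\pi\Z$, set
\[
 p=\rho f_\rho/f,\qquad q=\rho f_\eta/f,\qquad D=p^2+q^2-p,\qquad\theta=d\psi+\eta\,du,
\]
and, where $D>0$,
\begin{equation}\label{eq:CP}
 g_f=D\,\frac{d\rho^2+d\eta^2}{\rho^2}
 +\frac{((1-p)\rho\,du-q\theta)^2+(p\theta-q\rho\,du)^2}{Df^2}.
\end{equation}
The theorem of Calderbank and Pedersen \cite[Theorem 1.1]{CP}, applied to $F=\rho^{-1/2}f$, states
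that $g_f$ is self-dual and Einstein with negative scalar curvature whenever
\begin{equation}\label{eq:linear}
 f_{\rho\rho}+f_{\eta\eta}=f_\rho/\rho.
\end{equation}
We need two kinds of behavior at $\rho=0$. Both appear in \cite{CS}; we check them here because we
will also use them for functions that do not satisfy \eqref{eq:linear}.

\smallskip
(a) \emph{Axis.} Suppose $f=1-\rho^2b$, with $b>0$ smooth in $(\eta,\rho^2)$. Then $p=-\rho^2p_1$,
$q=\rho^3q_1$ and $D=\rho^2D_1$, where $p_1$, $q_1$, $D_1$ are smooth in $(\eta,\rho^2)$ and
$p_1=D_1=2b$ at $\rho=0$. Thus
\[
 g_f=D_1(d\rho^2+d\eta^2)
 +\frac{((1-p)du-\rho^2q_1\theta)^2+\rho^2(p_1\theta+\rho^2q_1du)^2}{D_1f^2}.
\]
In the coordinates $(\rho e^{i\psi},\eta,u)$ the tensors $d\rho^2+\rho^2d\psi^2$ and $\rho^2d\psi$
are smooth. Since $p_1^2/(D_1f^2)-D_1$ is divisible by $\rho^2$, $g_f$ extends to a smooth metric
across $\rho=0$.

\smallskip
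(b) \emph{Infinity.} Suppose $f=\rho^2a$, with $a>0$ smooth in $(\eta,\rho^2)$. In the coframe
\begin{equation}\label{eq:coframe}
 d\rho/\rho,\qquad d\eta/\rho,\qquad du/\rho,\qquad\theta/\rho^2,
\end{equation}
which has constant structure coefficients, the components of $g_f$ are smooth functions of $a$,
$\rho a_\rho$ and $\rho a_\eta$. At $\rho=0$ we have $p=D=2$ and $q=0$, so
\[
 g_f=\frac{df^2+(2\theta)^2}{2f^2}+\frac{4a\,d\eta^2+a^{-1}du^2}{2f}+\OO(\rho).
\]
The area form of $4a\,d\eta^2+a^{-1}du^2$ is $d(2\theta)$. Hence, with $\rho^2$ as a boundary
coordinate, $g_f$ is locally ACH with contact structure $\ker\theta$. In particular, if it is
Einstein, the Einstein constant is $-3$.

\smallskip
The function $f_0=\frac12(1-\eta/\abs{\tau})$ solves \eqref{eq:linear}. It is of type (a) along
$\eta<0$ and of type (b) along $\eta>0$. If $\tau/\abs{\tau}=c+is$, then $p=c(1+c)$, $q=-s(1+c)$
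and $D=1+c$. Under the substitution
\begin{equation}\label{eq:ident}
 v=\frac{1}{2\abs{\tau}},\qquad\varphi=vf_0,\qquad\vartheta=\psi,
\end{equation}
both $g_{f_0}$ and \eqref{eq:g0} become
\[
 \frac{dv^2}{2f_0v^2}+\frac{df_0^2}{2f_0^2(1-f_0)}
 +\frac{2}{f_0^2}\Bigl(\frac{du}{2v}+(1-f_0)d\vartheta\Bigr)^2+\frac{2(1-f_0)}{f_0}d\vartheta^2.
\]
So \eqref{eq:ident} identifies $g_{f_0}$ with $g_0$, smoothly up to the axis and the boundary.

Our neck is defined by the solution
\begin{equation}\label{eq:f}
 f(\tau)=f_0(\tau-1)-f_0(\tau+1)=\frac{\rho^2}{2}\int_{-1}^1\frac{dx}{\abs{\tau-x}^3}.
\end{equation}
Take the closed upper half-plane, including $\infty$, with $\pm1$ removed. Form its product with
$\R\times\R/2\pi\Z$, and collapse the $\psi$-circles over the interval $(-1,1)$. Call the result
$\overline{N}{}^+$. Its ends are the sets $\{\abs{\tau_\pm}<1/2\}$, with coordinates
\begin{equation}\label{eq:ends+}
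 (\tau_+,u_+,\vartheta_+)=(\tau-1,\,u,\,u+\psi),\qquad
 (\tau_-,u_-,\vartheta_-)=(-\bar{\tau}-1,\,u,\,u-\psi).
\end{equation}
They are identified with $\{v>1\}\subset\overline{\HH}$ by \eqref{eq:ident}.

\begin{prop}\label{prop:SD}
The metric $g_f$ makes $N^+$ a neck. On the boundary, $\partial_\psi$ is tangent to the contact
structure exactly over $\tau=\infty$.
\end{prop}

\begin{proof}
\emph{Property} (N1). Let $c_1+is_1$ and $c_2+is_2$ be the unit vectors in the directions of
$\tau-1$ and $\tau+1$. Then $2f=c_2-c_1$, $2\rho f_\rho=c_1s_1^2-c_2s_2^2$ and
$2\rho f_\eta=s_2^3-s_1^3$. Since $1-c_1c_2\ge s_1s_2$, we get for $\rho>0$
\[
 4f^2D=(s_1^2+s_2^2)(1-c_1c_2)-2s_1^2s_2^2(c_1c_2+s_1s_2)
 \ge2s_1^2s_2^2(1-c_1c_2-s_1s_2)>0.
\]
The function $f$ is of type (a) along $\abs{\eta}<1$ and of type (b) along $\abs{\eta}>1$.
To treat $\tau=\infty$, put $\Theta=d\psi+\tau\,du$ and
$\kappa=p-\frac12+iq=2i\rho\,\partial_\tau\log(\rho^{-1/2}f)$. Then $D=\abs{\kappa}^2-\frac14$,
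and the second numerator in \eqref{eq:CP} is $\abs{\kappa\Theta+\frac12\overline{\Theta}}^2$. Let
\[
 \tau'=-1/\tau,\qquad(u',\psi')=(-\psi,u),\qquad f'=f/\abs{\tau}.
\]
Then $\Theta=\tau\Theta'$ and $\kappa=(\bar{\tau}/\tau)\kappa'$, so $g_f=g_{f'}$. The function
$f'=\frac12\rho'^2\int_{-1}^1\abs{1+x\tau'}^{-3}dx$ is of type (b) near $\tau'=0$. Hence $g_f$ is
locally ACH along the whole boundary, with contact form $du+\eta^{-1}d\psi$. This proves the last
assertion of the proposition.

In either set of coordinates \eqref{eq:ends+}, the metric has the form \eqref{eq:CP} with
$f=f_0(\tau_\pm)-f_0(\tau_\pm+2)$. We show below that it is asymptotic to $g_0$. The rest of
$\overline{N}{}^+$ is compact modulo translations, so (N1) follows.

\emph{Property} (N2). This is the Weitzenb\"ock argument for self-dual metrics of \cite{BR}. On
multiples of the metric, $L=\nabla^*\nabla+6$. Trace-free symmetric tensors are self-dual 2-forms
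with values in $\Lambda^-$, and on them $L=\nabla^*\nabla-2W^+-2W^-+\mathrm{scal}/6$.
The curvature of $\Lambda^-$ is anti-self-dual because the metric is Einstein. So the Hodge
Laplacian on such forms, which is nonnegative, is $\nabla^*\nabla-2W^++\mathrm{scal}/3$.
As $W^-=0$ and $\mathrm{scal}=-12$, we obtain $L\ge2$.

\emph{Property} (N3). Dilation by $R^{-1}$ replaces $(\tau_\pm,u)$ with $(R\tau_\pm,u/R)$ and
preserves the form of \eqref{eq:CP}. Denote the new variables by $(\tau,u)$ again. The shell
$\{R\le v\le2R\}$ now lies over $\{\frac14\le\abs{\tau}\le\frac12\}$, where
\[
 f=f_0-R^{-2}\rho^2e .
\]
Here $e$ is smooth in $(\eta,\rho^2)$, with all derivatives bounded independently of $R$.
A function $\rho^2a$ solves \eqref{eq:linear} if and only if $Pa=0$, where
$P=\partial_\rho^2+3\rho^{-1}\partial_\rho+\partial_\eta^2$. In particular $Pe=0$.

Let $\chi(\abs{\tau})$ be $0$ near $\frac14$ and $1$ near $\frac12$. Let $e_1(\eta)$ be the value of
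$P(\chi e)$ at $\rho=0$ for $\frac14<\eta<\frac12$, extended by zero. It is smooth and compactly
supported in this interval. Set
\[
 \hat{f}=f_0-R^{-2}\rho^2\bigl(\chi e-\tfrac18\rho^2\chi_0(\rho)e_1(\eta)\bigr),
\]
where $\chi_0=1$ near $0$, with support so small that the last term is supported in
$\frac14<\abs{\tau}<\frac12$. Define $g_R=g_{\hat{f}}$ on the shell. By (a) and (b), it is smooth
and locally ACH with the standard contact structure, and both $g_f-g_0$ and $g_R-g_0$ are
$\OO(R^{-2})$.

It remains to estimate $\Ric(g_R)+3g_R$ near the boundary. There $\hat{f}=\rho^2a$, and $Pa=0$ at
$\rho=0$ by construction. That is, $a=a_0(\eta)-\frac18a_0''(\eta)\rho^2+O(\rho^4)$. Fix $\eta_0$,
and let $\tilde{a}_0$ be the cubic Taylor polynomial of $a_0$ at $\eta_0$. Then
$\tilde{a}=\tilde{a}_0-\frac18\tilde{a}_0''\rho^2$ solves $P\tilde{a}=0$ exactly, and $a-\tilde{a}$
vanishes to order four at $(\eta_0,0)$. The components of $\Ric(g_R)+3g_R$ in the coframe
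\eqref{eq:coframe} are smooth functions of $a$ and its derivatives under $\rho\partial_\rho$ and
$\rho\partial_\eta$. These operators do not lower the order of vanishing, and $\tilde{a}$ defines
an Einstein metric. So the components vanish to order four at every point of $\rho=0$. They are
also $O(R^{-2})$ in every $C^j$ norm in $(\eta,\rho)$. Hence
$\Ric(g_R)+3g_R=\OO(R^{-2}\rho^4)$. Finally, $\rho^2$ is comparable to $f_0=\varphi/v$ there.
\end{proof}

\subsection{The K\"ahler neck}

Choose a smooth even function $j(t)$ with $\abs{\ddot{j}}\le\frac18$ and with $\dot{j}=-1$ for
$t\ge t_0$. Add a constant to $j$ so that $\int_0^\infty e^j\,dt=2$. Introduce the variable
$v=\int_0^te^{-j}dt\in\R$, and denote derivatives in $v$ by primes. Let $k(v)$ be an even function
with $k''=\lambda$, where $\lambda=e^{2j}$. Then
\begin{equation}\label{eq:curv}
 (\log\lambda)''=2\lambda(\ddot{j}+\dot{j}^2)\ge-\lambda/4.
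\end{equation}
For $t\ge t_0$ we have $e^{-j}=v+b$ with a constant $b$, and $k'=2-(v+b)^{-1}$. We normalize $k$ so
that $k=2v-\log(v+b)$ there. Define
\[
 N^-=\{(z,w)\in\C^2: f>0\},\qquad f=1-\abs{z}^2e^{k(v)}.
\]
This is an unbounded strictly pseudoconvex domain, hence Stein. Its ends $\{\pm t>t_0\}$ are mapped
biholomorphically onto a set $\{v_\pm>v_0\}\subset\HH$ by
$(z_\pm,w_\pm)=(ze^{\mp iw},\,\pm w+ib)$. Under these maps $f$ becomes $\varphi/v$, and
\begin{equation}\label{eq:ends-}
 (u_+,\vartheta_+)=(u,\,\vartheta-u),\qquad(u_-,\vartheta_-)=(-u,\,\vartheta+u).
\end{equation}

\begin{prop}\label{prop:K}
There is a K\"ahler-Einstein metric that makes $N^-$ a neck and induces the natural contact
structure on its boundary.
\end{prop}

\begin{proof}
\emph{Properties} (N1) \emph{and} (N3). Put $\mu=\frac13(k+\log\lambda)$, $\Phi=\mu-\log f$ and
$\zeta=dz+z\,\partial k$. By \eqref{eq:curv}, $\lambda/4\le\mu''\le C\lambda$. We compute
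\begin{equation}\label{eq:omega1}
 \omega_1:=\ddb\Phi=\frac{e^k}{f^2}\,i\zeta\wedge\bar{\zeta}
 +\frac{(1-f)\lambda+f\mu''}{4f}\,i\,dw\wedge d\bar{w}.
\end{equation}
Consequently $\det(\Phi_{i\bar{j}})=\frac14e^{3\Phi+E}$, where $E=\log(1+f(\mu''/\lambda-1))$.
On the ends, $\omega_1=\omega_0$ and $E=0$. The remaining part of $\overline{N}{}^-$ is compact
modulo translations, and there $\omega_1$ differs from $\ddb(-\log f)$ by a smooth form. So
$\omega_1$ is complete, locally ACH and of bounded geometry, and $E$, $dt$ and $d\log f$ are $\OO(1)$.

On a complete K\"ahler manifold of bounded geometry, with $E=\OO(1)$, the equation
\[
 (\omega_1+\ddb U)^2=e^{3U-E}\omega_1^2
\]
has a unique solution $U=\OO(1)$ for which $\omega=\omega_1+\ddb U$ is uniformly equivalent to
$\omega_1$ \cite[Theorem 4.4]{CY}. Then $\omega$ is Einstein, and it is translation invariant by
uniqueness.

Taking logarithms, we write the equation as $(\Delta'-3)U=-E$. Here $\Delta'$ is the average of the
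complex Laplacians of $\omega_1+s\,\ddb U$, $0\le s\le1$, and is uniformly elliptic. For small
$\delta>0$, the function $W=(f/\cosh t)^\delta$ satisfies $\Delta'W\le W$ and $E=\OO(W)$. Hence
$(\Delta'-3)(\pm U-CW)\ge0$ for large $C$, and the Omori--Yau maximum principle gives
$\abs{U}\le CW$. By Schauder estimates $U=\OO(W)$, which proves (N1).

On an end, $W$ is comparable to $v^{-\delta}(\varphi/v)^\delta$. Dilate the region
$\{R/2<v<4R\}$ by $R^{-1}$ and apply Lemma \ref{lem:decay} with $\varepsilon=R^{-\delta}$. We obtain
$g_N-g_0=\OO(v^{-\delta}(\varphi/v)^2)$. So (N3) holds with $g_R=g_0+\chi(v/R)(g_N-g_0)$, for a
fixed cutoff function $\chi$.

\emph{Property} (N2). By Section \ref{subsec:stability}, it suffices to show that the spectrum of
$\Box$ on $T^*$-valued $(2,1)$-forms is bounded away from zero. For $T^*$-valued forms we introduce
the singular norm
\[
 \norm{\beta}_*^2=\int\abs{\beta}^2(1-f)^{-1/2}\,dV\ge\norm{\beta}^2.
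\]
We claim that every $\dbar$-closed $\beta$ of type $(2,q)$, $q=1,2$, with $\norm{\beta}_*<\infty$
can be written as
\begin{equation}\label{eq:solve}
 \beta=\dbar\nu,\qquad\norm{\nu}_*\le C\norm{\beta}_*.
\end{equation}
Write $\beta=\beta_1\otimes dw+\beta_2\otimes\zeta$. By \eqref{eq:omega1}, $\norm{\beta}_*^2$ is
comparable to $\sum_i\int\abs{\beta_i}^2e^{-\Psi_i}dV$, where
\[
 \Psi_1=-\log f+\log\lambda+\tfrac12k+\log\abs{z},\qquad
 \Psi_2=-2\log f+\tfrac32k+\log\abs{z}.
\]
By \eqref{eq:curv}, both weights satisfy $\ddb\Psi_i\ge\ddb(-\log f+k/4)\ge c\,\omega$. Moreover,
\[
 \dbar\zeta=\tfrac14z\lambda\,d\bar{w}\otimes dw,\qquad
 \abs{\dbar\zeta}\le C\abs{z}f\le Ce^{-k/2}f\le C\abs{\zeta}.
\]
The form $\beta_2$ is closed, so Theorem \ref{thm:dbar} with weight $\Psi_2$ gives
$\beta_2=\dbar\nu_2$. Then $\beta-\dbar(\nu_2\otimes\zeta)=\beta_1'\otimes dw$, where $\beta_1'$ is
closed and $\norm{\beta_1'\otimes dw}_*\le C\norm{\beta}_*$. Applying the theorem again, with
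weight $\Psi_1$, proves \eqref{eq:solve}.

The function $(1-f)^{-1/2}$ is at most a constant times $1+d^{-1}$, where $d$ is the distance to the
line $\{z=0\}$, and its integrals over unit balls are uniformly bounded. Both facts follow from
invariance under translations, and under dilations on the ends. Sobolev embedding and elliptic
estimates on unit balls therefore give
\[
 \norm{\beta}_*\le C(\norm{\beta}+\norm{\Box\beta}+\norm{\Box^2\beta}).
\]
Now let $\beta$ be a closed form of type $(2,1)$ or $(2,2)$ in the spectral subspace of $\Box$ for
$[0,\varepsilon]$, where $\varepsilon\le1$. Then $\norm{\beta}_*\le C\norm{\beta}$, and by
\eqref{eq:solve} and completeness,
\[
 \norm{\beta}^2=(\nu,\dbar^*\beta)\le C\varepsilon^{1/2}\norm{\beta}^2.
\]
Hence $\beta=0$ if $\varepsilon$ is small. Finally, let $\beta$ be any $(2,1)$-form in this spectral
subspace. Then $\dbar\beta$ is closed and lies in the same subspace, so it vanishes. Thus $\beta$ is
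closed, and it vanishes too.
\end{proof}

\section{Proofs of the main theorems}

\subsection{The approximate solution}

We begin the proof of Theorem \ref{thm:glue}. By Lemma \ref{lem:chart}, we may assume that all the
given knots have adapted charts. We describe the construction for one pair $K$, $K'$; it is carried
out for all pairs at once. Let $\Omega'$ be the disjoint union of $\Omega$ and one copy of the
domain \eqref{eq:aux} for each pair.

Let $\sigma>0$ be small, and let $\delta$ be an exponent for which (N3) holds on both necks.
Choose $\ell\in2\pi\Z$ so large that
\[
 R:=\ell\sigma^2\quad\text{satisfies}\quad R^{-\delta}\le\sigma^3.
\]
Let $N^\pm_\ell$ be the quotient of $N^\pm$ by the translation by $\ell$. The dilation by
$\ell^{-1}$ identifies each end of $N_\ell^\pm$ with $\{v>v_0/\ell\}\subset\HH/\Z$. From now on $v$
denotes this rescaled coordinate. Remove $\{v\ge3\sigma\}$ from each end, remove
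$\{v\le\sigma^2/2\}$ from the adapted charts at $K$, $K_0$, $K_1$, $K'$, and identify the sets
$\{\sigma^2/2<v<3\sigma\}$ as follows. The ends $+$ and $-$ of $N^+_\ell$ are glued at $K$ and $K_0$,
respectively. The ends $-$ and $+$ of $N^-_\ell$ are glued at $K_1$ and $K'$, respectively.

\begin{lem}\label{lem:topology}
For every $\sigma$ and $\ell$, the resulting compact manifold is $\overline{X}$, and the contact
structure on its boundary is the fiber sum.
\end{lem}

\begin{proof}
The chain formed by the remaining parts of $N_\ell^+$, $\Omega_0$ and $N_\ell^-$ has a torus
action. We follow the angular coordinates along it, rescaling $u$ in each chart to have period
$\ell$. Let $(u,\psi)$ be the coordinates of $N^+_\ell$. By \eqref{eq:ends+}, the angular
coordinates at $K$ are $(u,u+\psi)$, and those at $K_0$ are $(u,u-\psi)$. Those at $K_1$ are
therefore $(-u,u-\psi)$. By \eqref{eq:ends-}, the coordinates of $N^-_\ell$ are $(u,-\psi)$, and
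those at $K'$ are $(u,-u-\psi)$. So the two twists cancel: the charts at $K$ and $K'$ are related by
$(u',\vartheta')=(u,-\vartheta)$.

We return to the normalization $u\in\R/\Z$ and use the coordinates $(u,\vartheta)$ of $K$ on the
whole chain. The orbit space is a rectangle. The $\vartheta$-circles collapse over one side, and
the opposite side is at infinity. Hence the chain is a round handle attached with the given
framings.

Along the side at infinity, the contact structure is $\ker(\cos\Lambda\,du+\sin\Lambda\,d\vartheta)$
with $\Lambda$ strictly monotone. The field $\partial_\vartheta$ is transverse to it on the two
K\"ahler pieces, because $z\ne0$ there. So, by Proposition \ref{prop:SD}, $\Lambda$ crosses $\pi\Z$
exactly once. Where the chain leaves $K$, we have $\tan\Lambda=2r^2$, so we may take
$\Lambda\in(0,\pi/2)$, and $\Lambda$ decreases. At the other end $\tan\Lambda=-2r'^2<0$. It follows
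that $\abs{\Lambda}<\pi/2$ throughout, and the coordinate $y=\tan\Lambda$ gives \eqref{eq:sum}.
\end{proof}

Define a metric $g=g_\sigma$ on $X$ by setting, in each gluing region,
\[
 g=\begin{cases}
 g_0+\chi(v/\sigma)(g_{\Omega'}-g_0), & v\ge\sigma,\\
 g_R, & v\le\sigma,
 \end{cases}
\]
where $\chi=0$ near $(-\infty,1]$ and $\chi=1$ near $[2,\infty)$. Elsewhere $g$ is the Cheng--Yau
metric or the metric of a neck. Note that $g=g_0$ for $2\sigma^2\le v\le\sigma$. By Section
\ref{subsec:ACH}, $g$ is ACH, with the contact structure of Lemma \ref{lem:topology}.

\subsection{The estimates}

Let $\mathcal{X}=C^{2,\alpha}\cap H^2$ and $\mathcal{Y}=C^{0,\alpha}\cap L^2$ be the spaces of
symmetric 2-tensors on $(X,g)$, each with the sum of the two norms. Put $Z=\Ric(g)+3g$.

\begin{prop}\label{prop:estimates}
For small $\sigma$, and with constants independent of $\sigma$, the metric $g$ has bounded geometry
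and satisfies \eqref{eq:stable}, the operator $L_g\colon\mathcal{X}\to\mathcal{Y}$ has a bounded
inverse, and $\norm{Z}_{\mathcal{Y}}\le C\sigma^{3/2}$.
\end{prop}

\begin{proof}
The curvature bounds follow from (N1), (N3) and \eqref{eq:seed}. For the injectivity radius, we only
have to check that passing from $N^\pm$ to $N^\pm_\ell$ creates no short loops. Within distance one
of the part of $N^\pm$ that is used, we have $\abs{du}\le C\ell\sigma$. A nontrivial deck
transformation changes $u$ by at least $\ell$. So it moves the points of this part by at least one
when $C\sigma<1$.

The tensor $Z$ is supported in the shells $\{\sigma\le v\le2\sigma\}$ and
$\{\sigma^2\le v\le2\sigma^2\}$. It is $\OO(\sigma^2(\varphi/v)^2)$ on the first by \eqref{eq:seed},
and $\OO(\sigma^3(\varphi/v)^2)$ on the second by (N3). By \eqref{eq:volume},
$\norm{Z}_{L^2}^2\le C(\sigma^4\sigma^{-1}+\sigma^6\sigma^{-2})$. This gives the bound on $Z$.

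Inequality \eqref{eq:stable} descends from $N^\pm$ to $N^\pm_\ell$ with the same constant. Indeed,
lift a compactly supported tensor, multiply it by a fixed cutoff function of $u/T$, apply
\eqref{eq:stable}, divide by $T$, and let $T\to\infty$.

Now choose $\chi_1$, $\chi_2$ on $X$ with $\chi_1^2+\chi_2^2=1$, varying only in the regions
$\{2\sigma^2<v<\sigma\}$, so that $\chi_1=1$ on the side of $\Omega'$ and $\chi_2=1$ on the side of
the necks. Since $d\log v$ is bounded, we can arrange $\abs{d\chi_i}\le C/\abs{\log\sigma}$.
On the support of $\chi_1$ we have $g-g_{\Omega'}=\OO(\sigma^2)$, and on that of $\chi_2$ we have
$g-g_N=\OO(\sigma^3)$. By Section \ref{subsec:stability},
\[
 (L_gh,h)=\sum_i(L_g(\chi_ih),\chi_ih)-\sum_i\int\abs{d\chi_i}^2\abs{h}^2
 \ge\Bigl(c-\frac{C}{\abs{\log\sigma}^2}\Bigr)\norm{h}^2.
\]
This is \eqref{eq:stable} for small $\sigma$. It follows that the self-adjoint operator
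$L_g\colon H^2\to L^2$ has a uniformly bounded inverse. The local estimate
\[
 \norm{h}_{C^{2,\alpha}(B_1)}\le C(\norm{L_gh}_{C^{0,\alpha}(B_2)}+\norm{h}_{L^2(B_2)})
\]
then bounds the inverse from $\mathcal{Y}$ to $\mathcal{X}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glue}]
As in \cite{Bi}, we solve the Einstein equation in Bianchi gauge:
\begin{equation}\label{eq:gauged}
 \Ric(g+h)+3(g+h)+\delta_{g+h}^*B=0,\qquad B=\delta_gh+\tfrac12d\tr_gh.
\end{equation}
The left-hand side is $Z+\frac12(L_gh+Z\circ h+h\circ Z)+Q(h)$, where, for small $h$ and $h'$,
\[
 \norm{Q(h)-Q(h')}_{\mathcal{Y}}
 \le C(\norm{h}_{\mathcal{X}}+\norm{h'}_{\mathcal{X}})\norm{h-h'}_{\mathcal{X}},\qquad Q(0)=0.
\]
The constant is uniform in $\sigma$, by bounded geometry.

To obtain decay at infinity we insert a small weight. For fixed $\sigma$, let $\varphi\le1$ be a
defining function of $\overline{X}$. Then $d\log\varphi=\OO(1)$ and $Z=\OO(\varphi^2)$, with
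constants depending on $\sigma$. Hence, as $\varepsilon\to0$, the operator
$\varphi^{-\varepsilon}L_g\varphi^\varepsilon$ tends to $L_g$ in norm, $\varphi^{-\varepsilon}Z$
tends to $Z$ in $\mathcal{Y}$, and $d\log\varphi^\varepsilon$ tends to zero in every $C^j$.
So for small $\varepsilon=\varepsilon(\sigma)>0$, the estimates for $L_g^{-1}$, $Z$ and $Q$ hold in
$\varphi^\varepsilon\mathcal{X}$ and $\varphi^\varepsilon\mathcal{Y}$, still with constants
independent of $\sigma$. For small $\sigma$, the contraction principle gives a solution of
\eqref{eq:gauged} with $\norm{\varphi^{-\varepsilon}h}_{\mathcal{X}}\le C\sigma^{3/2}$.

By elliptic regularity $h$ is smooth. The Bianchi identity for $g+h$ turns \eqref{eq:gauged} into
$(\nabla^*\nabla-\Ric)B=0$, where the connection and the Ricci tensor are those of $g+h$.
This Ricci tensor is negative and $B$ tends to zero at infinity, so $B=0$ by the maximum principle.
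Thus $g+h$ is Einstein. It is ACH with the same conformal infinity as $g$. It is strictly stable by
Section \ref{subsec:stability}, because $h$ is small in $C^2$.
\end{proof}

\subsection{Realization of contact structures}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We show that $(M,\xi)$ is a fiber sum of the boundaries of two Stein domains.
By Giroux \cite{Gi}, $\xi$ is supported by an open book $(\Sigma,\phi)$, and the open book
determines $\xi$ up to isotopy. After stabilization, $\Sigma$ has connected boundary and genus at
least two. Let $t_\partial$ be the right-handed Dehn twist about the boundary, which is central.
By the chain relation, $t_\partial$ is a product of right-handed twists about nonseparating curves,
and by conjugation the first curve can be any given nonseparating curve. Such twists generate the
mapping class group. Hence, for some $n\ge1$, $\phi\,t_\partial^n$ is a product of right-handed twists
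about nonseparating curves. The contact manifold $(M_+,\xi_+)$ supported by
$(\Sigma,\phi\,t_\partial^n)$ then bounds a Stein domain \cite{Gi}.

One recovers $(M,\xi)$ by an inadmissible transverse surgery on the binding $K$ of $M_+$
(see Conway \cite{Co}); we recall how. Let $u$ have period $2\pi$. Near $K$, we may take the pages to
be $\{\vartheta=\mathrm{const}\}$ and the supported contact form to be $a(y)(du+y\,d\vartheta)$,
$y\ge0$, with $a>0$ and $a'<0$. Extend $a$ to $y\ge-n$, keeping these inequalities. Replace $K$ with
the solid torus $S$ obtained from $\{-n\le y\le0\}$ by collapsing the orbits of
$\partial_\vartheta+n\partial_u$ at $y=-n$. With $\tilde{u}=u-n\vartheta$, the contact form is
$a(y)(d\tilde{u}+(y+n)d\vartheta)$. So it extends over the core of $S$ and is supported by the open
book with pages $\{\vartheta=\mathrm{const}\}$. This is $1/n$-surgery on the binding with respect to
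the page framing, which composes the monodromy with $t_\partial^{-n}$. The result is therefore
$(M,\xi)$.

On the standard sphere $S^3\subset\C^2$, put $u'=n\arg z_1$, $\vartheta'=\arg z_2-\arg z_1$ and
$y'=n\abs{z_2}^2$. These are coordinates on the lens space $S^3/\Z_n$, where $\Z_n$ acts by scalars,
and the contact structure is $\ker(du'+y'd\vartheta')$. The substitution
$(u,\vartheta,y)=(u',-\vartheta',-y')$ identifies the complement of the transverse knot
$K'=\{z_2=0\}$ with the interior of $S$. So $(M,\xi)$ is the fiber sum of $M_+$ and $S^3/\Z_n$ along
$K$ and $K'$. This lens space is tight, and tight lens spaces bound Stein domains
\cite[Theorem 2.1]{Ho}. Theorem \ref{thm:glue} now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ot}]
The union of the 0- and 1-handles is a boundary connected sum of copies of $S^1\times B^3$, or a
ball, so it is diffeomorphic to a Stein domain $\overline{\Omega}_1$. Make the attaching circles of
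the 2-handles transverse by an isotopy. For each of them take a unit ball in $\C^2$, and join the
framed attaching circle by a round handle to the unknot $\{z_2=0\}\subset S^3$ with its zero framing.
The ball and the round handle together form the required 2-handle. So we obtain $\overline{X}$, with
some contact structure $\xi_0$ on its boundary.

Next, let $T\subset\partial\Omega_1$ be a transverse knot disjoint from the attaching circles.
Join $T$ by a round handle to the knot $K_0$ in a new copy of $\Omega_0$. This only adds a collar
$S^1\times D^2\times[0,1]$ over a neighborhood of $T$, so it does not change $\overline{X}$.
The contact form on the solid torus $\partial\Omega_0\setminus K_0$ is
$\varkappa'du+2\varkappa\,d\vartheta$, and the vector $(\varkappa',2\varkappa)$ turns through the
angle $\pi$. Thus the effect on $\xi_0$ is the simple Lutz twist along $T$.

The proof of the Lutz--Martinet theorem \cite[Section 4.3]{Ge} reaches any homotopy class of
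cooriented plane fields from $\xi_0$ by Lutz twists. One first twists along a transverse knot of
which only the homology class is prescribed, and then along knots in disjoint Darboux balls.
All these knots can be chosen in the complement of the attaching circles in $\partial\Omega_1$,
because the first homology of this complement maps onto $H_1(\partial X)$. We perform at least one
twist, so the resulting contact structure is overtwisted, and we choose the twists so that it is
homotopic to $\xi$. By Eliashberg's theorem \cite{El}, homotopic overtwisted contact structures are
isotopic. It remains to apply Theorem \ref{thm:glue} to all the round handles at once, and to pull
back the metric by an extension of the isotopy to $\overline{X}$.
\end{proof}

\appendix
\section{On the stability of the Cheng--Yau metric in dimension two}

The following proof combines the improved decay technique of \cite{M1} with a change of the fiber
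metric.

\begin{prop}\label{prop:CY}
The Cheng--Yau metric $g$ of a Stein domain $\Omega$ is strictly stable.
\end{prop}

\begin{proof}
Let $\varphi$ be a smooth defining function with $-\varphi$ strictly plurisubharmonic on
$\overline{\Omega}$. The operator $L_g\colon H^2\to L^2$ is Fredholm, and its kernel lies in
$\varphi^{\delta/2}L^2$ for every $\delta<2$; see \cite[Proposition I.3.5]{Bi} and
\cite[Section 1.3]{M1}. By Section \ref{subsec:stability}, $L_g\ge0$, and it suffices to show that a
harmonic $T^*$-valued $(2,1)$-form $\beta\in\varphi^{1/2}L^2$ vanishes.

Let $e$ be a Hermitian metric on $T^*$ that is smooth on $\overline{\Omega}$, and let $g^*$ be the
metric induced by $g$. Then $C^{-1}\varphi^2e\le g^*\le C\varphi e$. For large $A$, the metric
$\tilde{e}=\varphi\exp(A\varphi)\,e$ has Nakano curvature at least
$\ddb(-\log\varphi)\ge c\,\omega$. It also satisfies
\[
 C^{-1}g^*\le\tilde{e}\le C\varphi^{-1}g^*.
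\]
By the second inequality, $\beta$ is square integrable for the fiber metric $\tilde{e}$. Theorem
\ref{thm:dbar} gives $\beta=\dbar\nu$ with $\nu$ square integrable for $\tilde{e}$, hence for $g^*$
by the first inequality. By completeness, $\norm{\beta}^2=(\nu,\dbar^*\beta)=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bi} O. Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques},
Ast\'erisque \textbf{265} (2000).

\bibitem{BR} O. Biquard and Y. Rollin, \emph{Wormholes in ACH Einstein manifolds},
Trans. Amer. Math. Soc. \textbf{361} (2009), 2021--2046.

\bibitem{CP} D. M. J. Calderbank and H. Pedersen, \emph{Selfdual Einstein metrics with torus
symmetry}, J. Differential Geom. \textbf{60} (2002), 485--521.

\bibitem{CS} D. M. J. Calderbank and M. A. Singer, \emph{Einstein metrics and complex
singularities}, Invent. Math. \textbf{156} (2004), 405--443.

\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on
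noncompact complex manifolds and the regularity of Fefferman's equation},
Comm. Pure Appl. Math. \textbf{33} (1980), 507--544.

\bibitem{CM} S. S. Chern and J. K. Moser, \emph{Real hypersurfaces in complex manifolds},
Acta Math. \textbf{133} (1974), 219--271.

\bibitem{Co} J. Conway, \emph{Transverse surgery on knots in contact 3-manifolds},
arXiv:1409.7077.

\bibitem{De} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e
vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{15} (1982), 457--511.

\bibitem{El} Y. Eliashberg, \emph{Classification of overtwisted contact structures on 3-manifolds},
Invent. Math. \textbf{98} (1989), 623--637.

\bibitem{EH} J. B. Etnyre and K. Honda, \emph{On the nonexistence of tight contact structures},
Ann. of Math. (2) \textbf{153} (2001), 749--766.

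\bibitem{Ge} H. Geiges, \emph{An introduction to contact topology},
Cambridge University Press, 2008.

\bibitem{Gi} E. Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions
sup\'erieures}, Proceedings of the ICM (Beijing, 2002), Vol. II, 405--414.

\bibitem{Ho} K. Honda, \emph{On the classification of tight contact structures I},
Geom. Topol. \textbf{4} (2000), 309--368.

\bibitem{Ko} N. Koiso, \emph{Einstein metrics and complex structures},
Invent. Math. \textbf{73} (1983), 71--106.

\bibitem{LM} J. M. Lee and R. Melrose, \emph{Boundary behaviour of the complex Monge--Amp\`ere
equation}, Acta Math. \textbf{148} (1982), 159--192.

\bibitem{M1} Y. Matsumoto, \emph{Deformation of Einstein metrics and $L^2$ cohomology on strictly
pseudoconvex domains}, arXiv:1603.02216.

\bibitem{M2} Y. Matsumoto, \emph{Einstein metrics on strictly pseudoconvex domains from the
viewpoint of bulk-boundary correspondence}, arXiv:1803.10380.

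\bibitem{MP} R. Mazzeo and F. Pacard, \emph{Maskit combinations of Poincar\'e-Einstein metrics},
Adv. Math. \textbf{204} (2006), 379--412.

\bibitem{Ro} J. C. Roth, \emph{Perturbations of K\"ahler-Einstein metrics},
Ph.D. thesis, University of Washington, 1999.

\end{thebibliography}

\end{document}
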